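\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{introA}{Theorem \ref{indep}}
\newtheorem*{introB}{Theorem \ref{finite}}
\newtheorem*{introC}{Theorems \ref{tests} and \ref{reach}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mc}{\mathcal}
\newcommand{\Sk}{\mathrm{Sk}}

\title{Cluster Monomials and Positivity Tests\\ in Laurent Phenomenon Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

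\begin{document}

\maketitle

\begin{abstract}
Alman-Lian-Tran found that positivity tests for circular planar electrical networks are governed by a Laurent phenomenon (LP) algebra, and conjectured that the minimal tests are its clusters. We study clusters and tests in arbitrary LP algebras. We first prove that the cluster monomials of every LP algebra are linearly independent. In finite type they form a basis, and Laurent positivity and positivity of the structure constants are both equivalent to positivity of the exchange polynomials. We then prove that a positivity test of the smallest size, valid at complex points, is always the cluster of an LP seed with the same upper algebra. In a skew-symmetrizable cluster algebra of full rank with primitive exchange relations, the smallest tests made of cluster and frozen variables are exactly the extended clusters.
\end{abstract}

\tableofcontents

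\section{Introduction}

By a theorem of Curtis-Ingerman-Morrow \cite{CIM}, the response matrices of circular planar electrical networks are cut out by the signs of their circular minors. There are exponentially many such minors, but Kenyon-Wilson \cite{KW} showed that $\binom n2$ of them suffice to recognize a well-connected network with $n$ boundary vertices. Alman-Lian-Tran \cite{ALT} observed that these \textit{positivity tests} behave like the tests for total positivity of Fomin-Zelevinsky \cite{FZtp}, except that the structure behind them is not a cluster algebra. It is a \textit{Laurent phenomenon (LP) algebra} in the sense of Lam-Pylyavskyy \cite{LP}, which they call $\mc{LM}_n$; see also the recent work of Bychkov-Guterman-Kazakov \cite{BGK}. They conjectured that, among sets of circular minors, the minimal tests are exactly the clusters. Scott \cite{Scott1} had made a similar conjecture for Grassmannians.

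Two general questions lie behind this work. How much of the theory of cluster algebras holds for LP algebras? And why should an efficient positivity test have anything to do with a cluster? In this paper we take up both questions for arbitrary LP algebras.

We begin with \textit{cluster monomials}, the products of variables from a single cluster. For cluster algebras, their linear independence was conjectured by Fomin-Zelevinsky. It was proved using categorification in the skew-symmetric case \cite{CKLP}, and using scattering diagrams in the skew-symmetrizable case \cite{GHKK}. Both methods start from an exchange matrix, which an LP algebra does not have. For the LP algebras attached to directed graphs \cite{LP2}, independence is due to Dantas e Moura-Telekicherla Kandalam-Woodruff \cite{DKW}. To our knowledge the general case was open.

\begin{introA}
The cluster monomials of every LP algebra are linearly independent. In fact, distinct cluster monomials have distinct leading exponents, in every cluster and for every generic weight order.
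\end{introA}

The proof is elementary, and gives a short new argument for cluster algebras as well. It rests on the fact, familiar from the tropical geometry of cluster varieties \cite{GHK}, that mutation preserves monomial valuations. The second assertion is an analogue of the valuative independence of theta functions, proved by Cheung-Magee-Mandel-Muller \cite{CMMM} with scattering diagrams.

Lam-Pylyavskyy also made two positivity conjectures for the LP algebras of graphs, which have finite type. These were recently proved by Glew and Glew-Pylyavskyy; see \cite{GP}. We find the exact condition under which such statements hold in any finite type.

\begin{introB}
The cluster monomials of an LP algebra of finite type form a basis. The following are equivalent: all exchange polynomials are positive; all Laurent expansions of cluster variables are positive; all structure constants of the basis are positive.
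\end{introB}

We then turn to tests. Following Scott, we require a test to be valid at complex points. Example \ref{realfails} shows that this is necessary in our generality. Let $N$ be the number of variables in an extended cluster.

\begin{introC}
A positivity test made of frozen variables and subtraction-free cluster variables has at least $N$ elements. If it has exactly $N$, then it is the extended cluster of an LP seed with the same upper algebra. It is an extended cluster of the original algebra if that algebra has finite type, or is a skew-symmetrizable cluster algebra of full rank with primitive exchange relations.
\end{introC}

Thus the Laurent phenomenon is a consequence of efficiency: every cluster variable is automatically a Laurent polynomial in the members of a smallest test. Theorem \ref{tests} even allows tests made of irreducible regular functions which are not cluster variables. For Grassmannians we obtain Scott's conjecture with ``minimal'' read as ``of smallest size,'' and we show that it is false for minimality under inclusion.

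Two questions remain open. We do not prove Laurent positivity in infinite type. And for a general LP algebra of infinite type, we do not know whether the seed attached to a test made of cluster variables can be reached from the initial seed by mutations.

The paper is organized as follows. In \S\ref{prelim} we recall LP algebras and state a unique factorization property, whose proof is in Appendix \ref{app}. In \S\ref{monomials} we prove Theorems \ref{indep} and \ref{finite}. In \S\ref{testsec} we prove Theorems \ref{tests} and \ref{reach}, and return to Grassmannians and electrical networks.

\section{Preliminaries: LP Algebras and Upper Algebras}\label{prelim}

Let $S$ be a unique factorization domain (UFD) with fraction field $K$, and let $\mc F$ be a field of rational functions in $n$ variables over $K$. We follow \cite[\S2]{LP}.

\begin{defn}
A \textbf{seed} $t$ consists of a \textbf{cluster} $x_1,\dots,x_n$, which freely generates $\mc F$ over $K$, and irreducible \textbf{exchange polynomials} $F_1,\dots,F_n\in S[x_1,\dots,x_n]$. Each $F_i$ is independent of $x_i$ and is divisible by no $x_j$. We write $L_t=S[x_1^{\pm1},\dots,x_n^{\pm1}]$.

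Let $\hat F_i$ be the quotient of $F_i$ by the unique monomial in the $x_j$, $j\ne i$, with the following property: for each $j\neq i$, substituting $F_j/X$ for $x_j$ in $\hat F_i$ gives a Laurent polynomial not divisible by $F_j$. The \textbf{mutation} $\mu_it$ is a seed in which $x_i$ is replaced by
\[x_i'=\hat F_i/x_i .\]
\end{defn}

We will not need the rule for the exchange polynomials of $\mu_it$, except in Remark \ref{allseeds}. The \textbf{LP algebra} $\mc A$ is the $S$-algebra generated by the \textbf{cluster variables} of all seeds obtained from a given one by mutations. Cluster variables are defined up to units of $S$. We fix a representative of each, and rescale the exchange polynomials accordingly. We say that $\mc A$ has \textbf{finite type} if it has finitely many seeds.

\begin{theorem}[{\cite[\S2 and Theorem 5.1]{LP}}]
The seeds of an LP algebra have the following properties.
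\begin{enumerate}
\item[(E1)] Mutating $\mu_it$ at $x_i'$ returns $t$.
\item[(E2)] Every cluster variable lies in $L_t$, for every seed $t$.
\item[(E3)] $x_i=\hat F_i/x_i'$ is a prime element of $L_{\mu_it}$, and it does not divide $x_j'$ there for $j\ne i$.
\end{enumerate}
\end{theorem}

Property (E2) is the Laurent phenomenon, and (E3) restates the definitions of $F_i$ and $\hat F_j$.

\begin{eg}\label{clusteralg}
Consider a skew-symmetrizable cluster algebra of geometric type \cite{FZ1}, with extended exchange matrix $\widetilde B$ and frozen variables $z_1,\dots,z_m$. We call it \textbf{primitive of full rank} if $\widetilde B$ has rank $n$ and the entries of each column have greatest common divisor $1$. Both conditions are preserved by mutation. The exchange binomials in each seed are then irreducible and pairwise coprime, and the cluster algebra is an LP algebra over $\Z[z_1,\dots,z_m]$ with $\hat F_i=F_i$ \cite[\S4]{LP}. Examples include all cluster algebras with principal coefficients and the coordinate rings of Grassmannians \cite{Scott2,GSV}.
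\end{eg}

\begin{defn}
The \textbf{upper algebra} is $U=\bigcap_tL_t\supset\mc A$. A \textbf{cluster monomial} is a monomial, with non-negative exponents, in the variables of one cluster.
\end{defn}

\begin{proposition}\label{ufd}
For every seed $t$, we have $U=L_t\cap\bigcap_iL_{\mu_it}$. The ring $U$ is a UFD, its units are those of $S$, and every cluster variable is prime in $U$. The valuation of each prime of $U$ is the valuation of a prime of $L_s$, for some seed $s$.
\end{proposition}

The first assertion is due to Berenstein-Fomin-Zelevinsky \cite{BFZ} for coprime cluster algebras, and to Du-Li \cite{DL} for LP algebras under an additional hypothesis. In Appendix \ref{app} we deduce the proposition from (E1)--(E3). It shows in particular that two cluster monomials are equal only if they have the same factors.

\section{Cluster Monomials}\label{monomials}

\subsection{Monomial Valuations}

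\begin{defn}
Let $x=(x_1,\dots,x_n)$ freely generate $\mc F$ over $K$. For $w\in\R^n$, the \textbf{monomial valuation} $\nu_{x,w}$ is the valuation of $\mc F$ given on Laurent polynomials by
\[\nu_{x,w}\Big(\sum_ac_ax^a\Big)=\min\{\langle w,a\rangle\mid c_a\ne0\}.\]
We write $\Sk(x)$ for the set of these valuations. We call $\nu_{x,w}$ \textbf{generic} if its value group has rank $n$, that is, if the coordinates of $w$ are linearly independent over $\Q$.
\end{defn}

A generic valuation takes distinct values on distinct Laurent monomials in $x$. So $\nu(f)$ determines the exponent at which the minimum above is attained, which we call the \textbf{leading exponent} of $f$.

\begin{lemma}\label{skeleton}
The set $\Sk(x)$ is the same for all clusters $x$ of $\mc A$.
\end{lemma}

\begin{proof}
Let $x'$ be obtained from $x$ by mutating at $x_1$, and let $\nu\in\Sk(x)$. Take $g=\sum_{k\ge0}g_k(x_1')^k$, with $g_k\in K[x_2^{\pm1},\dots,x_n^{\pm1}]$. Then $g=\sum_kg_k\hat F_1^kx_1^{-k}$. Distinct summands involve distinct powers of $x_1$, so
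\[\nu(g)=\min_k\big(\nu(g_k)+k\nu(x_1')\big).\]
As $\nu$ is monomial in $x_2,\dots,x_n$, this says that $\nu\in\Sk(x')$. The reverse inclusion follows from (E1).
\end{proof}

We write $\Sk$ for this common set. Note that genericity does not depend on the cluster.

\begin{lemma}\label{rigid}
Let $m$ be a monomial in the cluster of a seed $s$, and let $0\neq f\in L_s$. If $\nu(f)\ge\nu(m)$ for all $\nu\in\Sk$, then $f\in S\cdot m$.
\end{lemma}

\begin{proof}
Let $b$ be the exponent of $m$, and let $a$ be an exponent occurring in $f$. Then $\langle w,a-b\rangle\ge0$ for all $w\in\R^n$, so $a=b$.
\end{proof}

\subsection{Linear Independence}

\begin{theorem}\label{indep}
Let $\mc A$ be any LP algebra.
\begin{enumerate}
\item[(a)] Expand a cluster monomial $m$ in a cluster $x$. If the Newton polytope of the expansion contains a point $a$ with non-negative coordinates, then $m=x^a$.
\item[(b)] A generic $\nu\in\Sk$ takes distinct values on distinct cluster monomials.
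\item[(c)] The cluster monomials are linearly independent over $S$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) The Newton polytope meets the non-negative orthant in a rational polytope. It suffices to treat rational points $a$ of this intersection, since the conclusion forces the Newton polytope to be a point. Choose $k\geq1$ with $ka\in\Z^n$. For every $\nu=\nu_{x,w}$,
\[\nu(x^{ka})=k\langle w,a\rangle\ge k\nu(m)=\nu(m^k).\]
Let $s$ be a seed in which $m$ is a monomial. Since $ka\ge0$, property (E2) gives $x^{ka}\in L_s$. By Lemmas \ref{skeleton} and \ref{rigid}, $x^{ka}=c\,m^k$ with $c\in S$. Also $m^k$ is a Laurent polynomial in $x$ over $S$, so $c$ is a unit. Unique factorization in $U$ now gives $m=x^a$.

(b) Suppose that $\nu(m)=\nu(m')$, and write $m'=x^a$ in a cluster $x$, with $a\geq0$. Then $a$ is the leading exponent of $m$ in that cluster, so $m=m'$ by (a).

(c) In a nontrivial linear relation, the term with the smallest value of $\nu$ is unique by (b), so it cannot cancel.
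\end{proof}

\begin{rmk}
Part (a) strengthens the ``proper Laurent monomial property'' used in \cite{CKLP}. Property (E3) entered only to identify proportional cluster monomials. So pairwise non-proportional cluster monomials are linearly independent in any system of mutations $x_ix_i'=\hat F_i$, with $\hat F_i$ independent of $x_i$, which satisfies (E1) and (E2). This includes all cluster algebras of geometric type, with no assumption of skew-symmetrizability or full rank.
\end{rmk}

We obtain an analogue of the $g$-vector fan. Fix a cluster $x$ and a generic $\nu$, and write $g(f)\in\Z^n$ for the leading exponent of $f$ in $x$.

\begin{corollary}
For each cluster, the vectors $g(u)$ of its variables form a basis of $\Z^n$. The cones that they span form a simplicial fan which realizes the cluster complex. In particular, two distinct clusters with $n-1$ common variables are related by a mutation.
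\end{corollary}

\begin{proof}
In a mutation $uu'=\hat F$, the value $\nu(\hat F)$ is attained on one term of $\hat F$. So $g(u')+g(u)$ is an integer combination of the vectors of the other $n-1$ variables, and the first claim follows by induction. A lattice point in two cones is the leading exponent of a monomial in each of the two clusters. By Theorem \ref{indep}(b) these monomials are equal, so they involve only common variables. The cones are rational, so they meet in the face spanned by their common variables. Finally, a cone of codimension one lies in at most two maximal cones of a fan.
\end{proof}

\subsection{Finite Type}

Let $S_+\subset S$ be a subset which contains $0$ and $1$ and is closed under sums and products. The main example is $\Z_{\ge0}[z_1,\dots,z_m]\subset\Z[z_1,\dots,z_m]$. A Laurent polynomial is \textbf{positive} if its coefficients lie in $S_+$.

\begin{theorem}\label{finite}
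Let $\mc A$ be an LP algebra of finite type.
\begin{enumerate}
\item[(a)] The cluster monomials form an $S$-basis of $U$. In particular, $\mc A=U$.
\item[(b)] The following are equivalent:
\begin{enumerate}
\item[(i)] the exchange polynomials of all seeds are positive;
\item[(ii)] every cluster variable is a positive Laurent polynomial in every cluster;
\item[(iii)] every product of cluster variables is an $S_+$-linear combination of cluster monomials.
\end{enumerate}
When they hold, an element of $U$ is positive in every cluster if and only if it is an $S_+$-linear combination of cluster monomials.
\end{enumerate}
\end{theorem}

The idea is to remove the negative exponents of a Laurent monomial by mutating, in a way reminiscent of the broken lines of \cite{GHKK}. For a seed $t$ with cluster $x_t$ and $a\in\Z^n$, write $[t,a]f$ for the coefficient of $x_t^a$ in $f\in U$.

Suppose that $a_i=-k<0$, put $t'=\mu_it$, and expand $\hat F_i^k=\sum_e\gamma_ex_t^e$, with all $\gamma_e\neq0$. Let $a^e$ be the vector with $i$-th entry $k$ and $j$-th entry $a_j-e_j$ for $j\ne i$. The coefficient of $x_i^{-k}$ in $f$ is $\hat F_i^k$ times the coefficient of $(x_i')^k$. Hence
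\begin{equation}\label{descent}
[t,a]f=\sum_e\gamma_e\,[t',a^e]f .
\end{equation}
Moreover $x_{t'}^{a^e}=x_t^a\hat F_i^k/x_t^e$, so for every $\nu\in\Sk$,
\begin{equation}\label{drop}
\nu\big(x_{t'}^{a^e}\big)=\nu(x_t^a)+\nu(\hat F_i^k)-\nu(x_t^e)\le\nu(x_t^a).
\end{equation}

Let $\mc N\subset\Sk$ consist of the valuations $\nu_{x_s,w}$, where $s$ is any seed and $\pm w$ is a standard basis vector. This is a finite set of integer-valued valuations. Define the \textbf{height}
\[h(t,a)=\Big(\sum_{\nu\in\mc N}\nu(x_t^a),\ \#\{j\mid a_j<0\}\Big),\]
and order heights lexicographically.

\begin{lemma}\label{height}
In (\ref{descent}), $h(t',a^e)<h(t,a)$ for every $e$. For fixed $f\ne0$, the heights of the pairs with $[t,a]f\ne0$ form a well-ordered set.
\end{lemma}

\begin{proof}
By (\ref{drop}), the first component of the height does not increase. If it stays the same, then each coordinate of $e$ is both the smallest and the largest among the exponents of $\hat F_i^k$. So $\hat F_i$ has a single term. In that case $F_i\in S$ and $e\le0$, so the number of negative entries drops. For the second claim, $[t,a]f\ne0$ implies $\nu(x_t^a)\ge\nu(f)$ for all $\nu\in\mc N$.
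\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
(a) For each cluster monomial $m$, choose a seed $t(m)$ in which it is a monomial. Given $f\in U$, let $c_m\in S$ be the coefficient of $m$ in the expansion of $f$ in $t(m)$. There are finitely many seeds, so only finitely many $c_m$ are nonzero. Put $f'=f-\sum_mc_mm$. By Theorem \ref{indep}(a), the coefficient of $m$ in the expansion of $f'$ in $t(m)$ is zero, for every $m$.

Suppose that $f'\ne0$. Fix a generic $\nu$, and let $a(t)$ be the leading exponent of $f'$ in the seed $t$. Choose $t$ with $h(t,a(t))$ minimal, and put $a=a(t)$. If $a_i=-k<0$, let $e$ be the leading exponent of $\hat F_i^k$. Equality then holds in (\ref{drop}), so $a(\mu_it)=a^e$, contradicting Lemma \ref{height}. Thus $a\ge0$, and $m=x_t^a$ is a cluster monomial with $\nu(m)=\nu(f')$. But then $m$ occurs in the expansion of $f'$ in $t(m)$, a contradiction. So the cluster monomials span $U$, and they are independent by Theorem \ref{indep}.

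(b) Assume (i), and let $m$ be a cluster monomial. We prove that every nonzero coefficient $[t,a]m$ lies in $S_+$, by induction on the height. If $a\ge0$, the coefficient is $1$ by Theorem \ref{indep}(a). Otherwise we apply (\ref{descent}), in which all $\gamma_e\in S_+$. This proves (ii).

By the proof of (a), the coordinates of $f\in U$ in our basis are among its Laurent coefficients. Hence (ii) implies (iii), as well as the last sentence of the theorem. Finally, assume (iii), and write $\hat F_i=F_i/x^b$. Then $x_ix_i'x^b=F_i$ is a product of cluster variables, and the terms of $F_i$ are its expansion in cluster monomials. So $F_i$ is positive.
\end{proof}

\begin{rmk}\label{allseeds}
In (i), it is not enough to consider one seed. Over $S=\Z[q]$, take $F_1=1+q+x_2$ and $F_2=1+q^3+x_1$. Mutation at $x_1$ cancels a factor $1+q$ and replaces $F_2$ by $(1-q+q^2)x_1'+1$. The next cluster variable is
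\[\frac{1+q^3+x_1+(1-q+q^2)x_2}{x_1x_2}.\]
\end{rmk}

\section{Positivity Tests}\label{testsec}

\subsection{Tests and Laurent Charts}

Let $\mc A$ now be an LP algebra over $\Z[z_1,\dots,z_m]$, and put $N=n+m$. We call the $z_l$ \textbf{frozen variables}. A cluster together with the frozen variables is an \textbf{extended cluster}. We assume that no exchange polynomial is a single term in the variables of its extended cluster. We extend scalars to
\[S=\Q[z_1^{\pm1},\dots,z_m^{\pm1}],\]
which preserves (E1)--(E3), and we form $L_t$ and $U$ over this ring.

It is enough to check our assumption on one seed. Indeed, if it holds in one seed, then every unit of $U$ lies in $S$, whereas an exchange polynomial with a single term would make a cluster variable invertible in $U$.

Fix a seed, and from now on write $x=(x_1,\dots,x_N)$ for its extended cluster. Monomial valuations are now taken over $\Q$, with weights $w\in\R^N$. The proof of Lemma \ref{skeleton} applies unchanged.

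\begin{defn}
A finite set $C\subset U$ is a \textbf{positivity test} if every ring homomorphism $U\to\C$ which maps $C$ into $\R_{>0}$ also maps $x_1,\dots,x_N$ into $\R_{>0}$. It is a \textbf{Laurent chart} if it consists of $N$ algebraically independent elements $y_1,\dots,y_N$ with $U\subset\Q[y_1^{\pm1},\dots,y_N^{\pm1}]$.
\end{defn}

If all exchange polynomials have non-negative coefficients, as in a cluster algebra, then a test certifies the positivity of every cluster variable, and the choice of $x$ does not matter.

\begin{defn}
An element of $U$ is \textbf{subtraction-free} if it is a ratio of nonzero polynomials in $x$ with non-negative coefficients. It is \textbf{admissible} if it is subtraction-free and is either a frozen variable, or an irreducible element of $U$ whose order along each hypersurface $z_l=0$ is zero.
\end{defn}

Every subtraction-free cluster variable is admissible. It is irreducible by Proposition \ref{ufd}. Its order along $z_l=0$ is zero by induction on the number of mutations, because no exchange polynomial is divisible by $z_l$.

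\begin{theorem}\label{tests}
Let $C$ be a set of admissible elements. If $C$ is a positivity test, then $|C|\ge N$. If $|C|=N$, the following are equivalent.
\begin{itemize}
\item[$\mathsf P$:] $C$ is a positivity test.
\item[$\mathsf L$:] $C$ is a Laurent chart.
\item[$\mathsf C$:] $C$ is the extended cluster of an LP seed over $S$ whose upper algebra is $U$.
\end{itemize}
\end{theorem}

\subsection{Proof of Theorem \ref{tests}}

Write $C=\{y_1,y_2,\dots\}$, and regard $y=(y_i)$ as a regular map on the torus $T=(\C^*)^N$ with coordinates $x$. Each point of $T$ defines a homomorphism $U\to\C$. The \textbf{tropicalization} of $y$ is the piecewise linear map
\[Y(w)=\big(\nu_{x,w}(y_i)\big)_i .\]
Because the $y_i$ are subtraction-free, the coefficients at the vertices of their Newton polytopes are positive, and
\begin{equation}\label{trop}
-\log y(e^{-w})=Y(w)+O(1)\qquad(w\in\R^N),
\end{equation}
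where the logarithm and exponential are taken coordinatewise.

Put $\Omega_x=\bigwedge_idx_i/x_i$, and define $\Omega_y$ in the same way. The form $\Omega_x$ only changes sign under mutation. So, by Proposition \ref{ufd}, it has order zero along every prime of $U$. We use two standard facts about a prime divisor $E$ on a normal variety with function field $\Q(x)$; see \cite[\S1]{GHK} and \cite[\S2.3]{KM}.
\begin{enumerate}
\item[(F1)] The order of $\Omega_x$ along $E$ is at least $-1$, with equality if and only if the valuation of $E$ lies in $\Sk(x)$.
\item[(F2)] Suppose that $E$ has a center $Z$ on a smooth model, and that a local volume form of that model has order $1$ along $E$. Then $Z$ has codimension $2$, and the valuation of $E$ is that of the exceptional divisor of the blow-up of $Z$ at its generic point.
\end{enumerate}

Until further notice, assume that $C$ is a positivity test. The first step is a count of sign patterns, as in the theory of fans in real algebraic geometry \cite{ABR}.

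\begin{lemma}\label{unimodular}
We have $|C|\ge N$. If $|C|=N$, then every linear piece of $Y$ has determinant $\pm1$, and $C$ contains all frozen variables.
\end{lemma}

\begin{proof}
Choose $w\in\Z^N$ such that each $y_i$ has a single term $c_ix^{g_i}$ of smallest weight. Every maximal cone of linearity of $Y$ contains such a $w$ in its interior. Let $G$ be the matrix with rows $g_i$. For $\xi\in T$ and real $s\to0^+$,
\begin{equation}\label{lead}
\frac{y_i(\xi_1s^{w_1},\dots,\xi_Ns^{w_N})}{c_is^{\langle w,g_i\rangle}}=\xi^{g_i}+O(s),
\end{equation}
and the left side extends to a polynomial in $s$.

If $G$ has rank less than $N$ modulo $2$, there is a vector of signs $\xi\ne(1,\dots,1)$ with $\xi^{g_i}=1$ for all $i$. For small $s$, this gives a real point which is not positive, but at which all $y_i$ are positive. Hence $|C|\ge N$, and $\det G$ is odd if $|C|=N$.

Suppose that $|C|=N$ and $|\det G|>1$. Then there is a vector of roots of unity $\xi\ne(1,\dots,1)$ with $\xi^{g_i}=1$ for all $i$. The monomial map with matrix $G$ is a local isomorphism at $\xi$. By the implicit function theorem, there are points $\xi(s)\to\xi$ at which the left sides of (\ref{lead}) all equal $1$. This again contradicts the definition of a test.

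It follows that $Y(w)\ne0$ for $w\ne0$. If $z_l\notin C$, then $Y$ would vanish on the weight which is $1$ on $z_l$ and $0$ on the other variables.
\end{proof}

From now on, let $|C|=N$. The local argument in the next lemma is the reason why real fibered morphisms are unramified at real points; compare \cite{KS}.

\begin{lemma}\label{birational}
The map $y$ restricts to a diffeomorphism of $\R_{>0}^N$ onto itself, and $\Q(y)=\Q(x)$.
\end{lemma}

\begin{proof}
Since $Y$ is continuous, positively homogeneous, and nonzero away from the origin, (\ref{trop}) shows that $y:\R^N_{>0}\to\R^N_{>0}$ is proper.

Let $p\in\R^N_{>0}$ and $\eta\in\R^N$. The fiber of $y$ through $p$ is a complex subvariety of $T$ contained in $\R^N$, so it is finite. The equation $y(p')=y(p)+\tau\eta$ therefore defines a curve through $(p',\tau)=(p,0)$ on which $\tau$ is not constant. Parametrize a branch as
\[\tau=\sigma^r,\qquad p'=\sum_{k\ge0}p_k\sigma^k .\]
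Because $C$ is a test, $p'$ is real whenever $\sigma^r$ is real and small. So $p_k$ and $e^{\pi ik/r}p_k$ are both real, and $p_k=0$ unless $r\mid k$. Thus $p'$ is holomorphic in $\tau$, and $dy_p(p_r)=\eta$. As $\eta$ was arbitrary, $dy_p$ is invertible.

A proper local diffeomorphism of $\R^N_{>0}$ is a covering map, hence a diffeomorphism. So each point of $\R_{>0}^N$ has exactly one preimage in $T$. These points are Zariski dense, so $y$ has degree $1$.
\end{proof}

\begin{lemma}\label{volume}
We have $\Sk(y)=\Sk(x)$, and $\Omega_y$ is a nonzero constant multiple of $\Omega_x$.
\end{lemma}

\begin{proof}
If the coordinates of $w$ are linearly independent over $\Q$, then so are those of $Y(w)$, by Lemma \ref{unimodular}. Then $\nu_{x,w}$ takes distinct values on distinct Laurent monomials in $y$, so
\[\nu_{x,w}=\nu_{y,Y(w)}.\]
By continuity, this holds for all $w$. The image of $Y$ is a closed cone. By (\ref{trop}) and Lemma \ref{birational}, every point of $\R^N$ lies within a fixed distance of this cone. So $Y$ is onto, and $\Sk(y)=\Sk(x)$.

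Now write $\Omega_y=J\,\Omega_x$, so that $J=\det(x_j\partial_jy_i/y_i)\neq0$. Every entry of this matrix has non-negative value under every $\nu\in\Sk(x)$, and hence $\nu(J)\ge0$. Suppose that $J$ had a pole along a prime divisor of the torus $\operatorname{Spec}\Q[x^{\pm1}]$. By (F1), the valuation of this divisor would lie in $\Sk(y)=\Sk(x)$. This is impossible, because it vanishes on all $x_j$. So $J$ is a Laurent polynomial in $x$ with $\nu(J)\ge0$ for all $\nu\in\Sk(x)$, that is, a constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tests}]
The bound $|C|\geq N$ is part of Lemma \ref{unimodular}.

$\mathsf P\Rightarrow\mathsf L$. Let $T_y=\operatorname{Spec}\Q[y^{\pm1}]$, and let $P$ be a prime of $U[y^{-1}]$, the localization of $U$ at all the $y_i$. By Proposition \ref{ufd}, $P$ is a prime divisor on the torus of some seed. By Lemma \ref{volume}, the map $y$ from this torus to $T_y$ is defined and \'etale at the generic point of $P$. As it is birational, the valuation of $P$ is that of a prime divisor of $T_y$.

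Let $h$ be an irreducible element of $\Q[y^{\pm1}]$. Each $y_i$ is frozen or prime in $U$, and all frozen variables are among the $y_i$. So the units of $U[y^{-1}]$ are the rational multiples of Laurent monomials in $y$, and $h$ is not one of them. Hence $h$ is divisible by some prime $P$ of $U[y^{-1}]$. By the previous paragraph, the valuation of $P$ is that of the divisor $h=0$. So no element of $U$ has a pole along $h=0$. Since $h$ was arbitrary, $U\subset\Q[y^{\pm1}]$.

$\mathsf P\Rightarrow\mathsf C$. Let $y_i$ be a non-frozen element of $C$, and let $v_i$ be its valuation as a prime of $U$. Then $v_i(y_i)=1$, and $v_i(y_j)=0$ for $j\ne i$. So $v_i$ has a center on the smooth variety $\operatorname{Spec}\Q[y_i,y_j^{\pm1}\mid j\ne i]$, contained in $y_i=0$. The volume form $y_i\Omega_y$ of this variety has order $1$ along $v_i$, by Lemma \ref{volume}. By (F2), $v_i$ is obtained by blowing up a subvariety $y_i=G_i=0$. Here we may take $G_i$ to be an irreducible polynomial over $S$ in the other non-frozen $y_j$, divisible by none of them.

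The non-frozen $y_i$ and the $G_i$ thus form an LP seed $s$. The valuation $v_i$ is that of the prime $y_i$ of $L_{\mu_is}$. By Proposition \ref{ufd} and (\ref{twocharts}) below, the upper algebra of $s$ is
\[\{f\in\Q[y^{\pm1}]\mid v_i(f)\ge0\text{ for all non-frozen }y_i\}.\]
This is $U$, because $U$ is a UFD and $U[y^{-1}]=\Q[y^{\pm1}]$.

$\mathsf C\Rightarrow\mathsf L$ is the definition of the upper algebra.

$\mathsf L\Rightarrow\mathsf P$. We have $U[y^{-1}]=\Q[y^{\pm1}]$. So $\Omega_x$ has no zeros or poles on $T_y$, and $\Omega_x=c\,y^a\Omega_y$ for some $a\in\Z^N$. If $a\neq0$, then $\Omega_x$ has a pole of order at least $2$ along a toric divisor of $T_y$, contradicting (F1). Hence $\Omega_x=c\,\Omega_y$.

By (F1) again, $\nu_{x,w}\in\Sk(y)$ for every primitive $w\in\Z^N$, so $Y(w)\ne0$ for these $w$. The cones of linearity of $Y$ are rational, so $Y$ vanishes only at the origin. By (\ref{trop}), $y:\R_{>0}^N\to\R^N_{>0}$ is proper. It is a local diffeomorphism because $\Omega_x=c\,\Omega_y$, so it is onto. A homomorphism $U\to\C$ which is positive on $C$ extends to $\Q[y^{\pm1}]$, and is determined by its values on $C$. It is therefore evaluation at a point of $\R^N_{>0}$.
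\end{proof}

\subsection{Tests and Mutation}

The seed in Theorem \ref{tests} need not be reachable from the initial seed when the $y_i$ are not cluster variables. For instance, a cluster variety can carry two cluster structures which are not related by mutations \cite{Zhou}. We now give two settings in which it is reachable.

\begin{theorem}\label{reach}
Let $C$ be a positivity test consisting of $N$ admissible elements.
\begin{enumerate}
\item[(a)] If $\mc A$ has finite type, then $C$ is an extended cluster of $\mc A$, up to constant factors.
\item[(b)] If $\mc A$ is a cluster algebra which is primitive of full rank, and $C$ consists of cluster and frozen variables, then $C$ is an extended cluster of $\mc A$.
\end{enumerate}
\end{theorem}

In case (b), every cluster variable is subtraction-free and every extended cluster is a test. So the smallest tests made of cluster and frozen variables are \textit{exactly} the extended clusters.

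For (b), we use two known results about skew-symmetrizable cluster algebras.
\begin{enumerate}
\item[(K1)] Suppose that $\widetilde B$ has full rank. Then the field $\Q(x)$ has a Poisson bracket such that, in every extended cluster, $\{x_k,x_l\}=\lambda_{kl}x_kx_l$ with $\lambda_{kl}\in\Q$, and $\sum_l\lambda_{kl}b_{lk}\ne0$ for each mutable index $k$ \cite[Chapter 4]{GSV}, \cite[\S3]{BZ}.
\item[(K2)] If a cluster variable $u$ does not appear in the denominator of a cluster variable $u'$, in some cluster containing $u$, then $u$ and $u'$ lie in a common cluster. If every two members of a set of cluster variables lie in a common cluster, then the whole set lies in one cluster \cite{CL}.
\end{enumerate}
The passage from log-canonical pairs to compatible pairs in the proof below is a result of Cao \cite{Cao}; we include a short argument.

\begin{proof}[Proof of Theorem \ref{reach}]
(a) Let $M$ be the product of the $n$ non-frozen $y_i$. The valuations of \S\ref{monomials} are the elements of $\Sk(x)$ which give the frozen variables weight zero. By Lemma \ref{volume}, they are also monomial in $y$. Fix a generic one, $\nu$.

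Expand $M$ in the basis of Theorem \ref{finite}(a). By Theorem \ref{indep}(b), $\nu(M)=\nu(m)$ for some cluster monomial $m$. So $M$ occurs in the Laurent expansion of $m$ in $y$, and $\nu'(M)\ge\nu'(m)$ for all valuations $\nu'$ of \S\ref{monomials}. By Lemma \ref{rigid}, $M=c\,m$ with $c\in S$. Since $m\in\Q[y^{\pm1}]$, the element $c$ is a unit. By unique factorization, the $n$ non-frozen $y_i$ are associates of the $n$ variables of one cluster. Their orders along each $z_l=0$ are zero, so the units involved are constants.

(b) The bracket in (K1) preserves each $L_t$, and hence $U$. So
\[c_{ij}=\frac{\{y_i,y_j\}}{y_iy_j}=\sum_{k,l}\lambda_{kl}\,\frac{x_k\partial_ky_i}{y_i}\,\frac{x_l\partial_ly_j}{y_j}\]
lies in $U[y^{-1}]=\Q[y^{\pm1}]$. The right side shows that $\nu(c_{ij})\ge0$ for all $\nu\in\Sk(x)=\Sk(y)$. Hence $c_{ij}$ is a constant.

Let $y_i,y_j$ be distinct non-frozen elements of $C$. Choose a seed $s$ containing $y_i$, and let $F$ be the exchange binomial of $y_i$ in $s$. The derivation $f\mapsto\{y_i,f\}/y_i$ acts diagonally on Laurent monomials, so it defines a $\Q$-grading of $L_s$. In this grading $y_i$ and $y_j$ are homogeneous. By (K1), the two terms of $F$ have different degrees.

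For $r>0$, the coefficient of $y_i^{-r}$ in $y_j$ is homogeneous. It is also divisible by $F^r$, because $y_j$ remains Laurent after mutating at $y_i$. But every factor of a nonzero homogeneous Laurent polynomial is homogeneous, so this coefficient is zero. Thus $y_i$ does not appear in the denominator of $y_j$. By (K2), the $n$ non-frozen elements of $C$ form a cluster.
\end{proof}

\begin{eg}\label{realfails}
Real points do not suffice. In the Kronecker cluster algebra with principal coefficients,
\[x_1x_1'=z_1+x_2^2,\qquad x_2x_2'=1+z_2x_1^2 .\]
At a real point where $z_1,z_2,x_1',x_2'$ are positive, $x_1$ and $x_2$ are positive too. But $x_1'$ and $x_2'$ do not lie in a common cluster.
\end{eg}

\subsection{Grassmannians and Electrical Networks}

Scott \cite{Scott1} calls a set of Pl\"ucker coordinates a positivity test if, at every complex point of the Grassmannian where these coordinates are real and positive, all Pl\"ucker coordinates are. He conjectured that the tests which are minimal under inclusion are the maximal weakly separated collections.

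\begin{corollary}\label{grass}
A positivity test for $\mathrm{Gr}(k,r)$ has at least $k(r-k)+1$ Pl\"ucker coordinates. The tests of this size are exactly the maximal weakly separated collections.
\end{corollary}

\begin{proof}
The Pl\"ucker coordinates are cluster or frozen variables of a cluster algebra as in Example \ref{clusteralg}, with $N=k(r-k)+1$ \cite{Scott2}. The extended clusters consisting of Pl\"ucker coordinates are the maximal weakly separated collections \cite{OPS}. A homomorphism $U\to\C$ restricts to a point of the affine cone over the Grassmannian, so a test in Scott's sense is a test in ours. Now apply Theorems \ref{tests} and \ref{reach}(b).
\end{proof}

\begin{eg}
The conjecture is false for minimality under inclusion. In $\mathrm{Gr}(2,6)$, let $C$ consist of the six frozen coordinates and $p_{13},p_{14},p_{25},p_{36}$. The Pl\"ucker relations give
\begin{gather*}
p_{35}(p_{12}p_{34}+p_{14}p_{23})=p_{13}(p_{25}p_{34}+p_{23}p_{45}),\\
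p_{46}p_{35}=p_{34}p_{56}+p_{36}p_{45},\qquad p_{15}p_{46}=p_{14}p_{56}+p_{16}p_{45}.
\end{gather*}
If $C$ is positive, then so are $p_{35}$, $p_{46}$, and $p_{15}$, in turn. As $p_{13},p_{14},p_{15}$ is a cluster, $C$ is a test. It has $10$ elements and contains no triangulation of the hexagon. By Corollary \ref{grass}, no proper subset is a test.
\end{eg}

Finally, consider the algebra $\mc{LM}_n$. In \cite[\S4]{ALT} it is identified with the polynomial ring in the off-diagonal entries of a symmetric $n\times n$ matrix, and every circular minor is shown to be subtraction-free in the initial extended cluster.

Theorem \ref{indep} gives the linear independence of all cluster monomials of $\mc{LM}_n$, including those from clusters which do not consist of minors. Now take $\binom n2$ circular minors, each a cluster or frozen variable, whose positivity forces that of all circular minors of a complex symmetric matrix. By Theorem \ref{tests}, they form the extended cluster of an LP seed with the same upper algebra as $\mc{LM}_n$. In particular, every entry of the response matrix is a Laurent polynomial in them.

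\appendix

\section{Proof of Proposition \ref{ufd}}\label{app}

For a seed $t$ and a variable $u$ of its cluster, write $\mu_ut$ for the mutation at $u$, and $uu'=\hat F$ for the exchange relation. By (E3), $u$ is prime in $L_{\mu_ut}$. Let $v_{t,u}$ be its valuation.

Let $B$ be the ring of Laurent polynomials over $S$ in the other variables of $t$. For $f=\sum_kf_ku^k$ with $f_k\in B$, we have $v_{t,u}(f)=\min_k(k+\operatorname{ord}_{\hat F}f_k)$. It follows that
\begin{equation}\label{twocharts}
R_{t,u}:=L_t\cap L_{\mu_ut}=\{f\in L_t\mid v_{t,u}(f)\ge0\}=B[u,u'].
\end{equation}

\begin{lemma}\label{sameval}
If $t'$ is obtained from $t$ by mutating at a variable other than $u$, then $v_{t,u}=v_{t',u}$.
\end{lemma}

\begin{proof}
Write $v=v_{t,u}$ and $v'=v_{t',u}$. The valuation $v$ vanishes on every variable of $t'$ other than $u$. For the variables shared with $t$ this is clear, and for the new one it is (E3). By (E2), $v$ is also non-negative on every cluster variable. By (\ref{twocharts}), $v\ge0$ on $R_{t',u}$.

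Let $0\ne f\in R_{t',u}$. Then $f/u^{v'(f)}\in R_{t',u}$, again by (\ref{twocharts}). Since $v(u)=1$, we get $v(f)\ge v'(f)$. By symmetry, $v'\ge v$ on $R_{t,u}$. Both rings contain $\mc A$, whose fraction field is $\mc F$. So $v=v'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ufd}]
Let $\mc P_t$ consist of the valuations of the primes of $L_t$, together with the $n$ valuations $v_{t,u}$. We claim that $\mc P_t=\mc P_{t'}$ for $t'=\mu_ut$.

Since $L_t[\hat F^{-1}]=L_{t'}[\hat F^{-1}]$, the primes other than $\hat F$ of the two rings give the same valuations. The prime $\hat F$ of $L_t$ gives $v_{t',u'}$, and the prime $\hat F$ of $L_{t'}$ gives $v_{t,u}$. The remaining valuations agree by Lemma \ref{sameval}.

So $\mc P=\mc P_t$ does not depend on $t$, and it is the set of valuations of all primes of all the rings $L_s$. Each $L_s$ is a UFD, so
\[U=\{f\in\mc F\mid v(f)\ge0\text{ for all }v\in\mc P\}.\]
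By (\ref{twocharts}), this ring is $L_t\cap\bigcap_uL_{\mu_ut}$.

A nonzero element of $\mc F$ has nonzero value under only finitely many $v\in\mc P$. A variable $u$ of $t$ has value $1$ under $v_{t,u}$, and value $0$ under all other members of $\mc P$. If $p$ is a prime of $L_t$, then $p\prod_uu^{-v_{t,u}(p)}$ has value $1$ under the valuation of $p$, and value $0$ under all others. Hence $U$ is a UFD whose primes are these elements, and the cluster variables are among them. A unit of $U$ is a unit of $L_t$ on which all $v_{t,u}$ vanish, so it is a unit of $S$.
\end{proof}

\end{document}
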